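\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rem}[thrm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\s}{\sigma}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Linear hyperbolic groups with property (T)]{Cochains on reduced words\\ and linear hyperbolic groups with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p\ge5$ we construct an infinite hyperbolic group with Kazhdan's property (T), of virtual cohomological dimension $2$, which embeds in $SL_6$ over a polynomial ring of characteristic $p$ and is residually a finite $p$-group. Thus there exist linear, and in particular residually finite, infinite hyperbolic Kazhdan groups which are not commensurable with lattices of rank one.
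\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The study of finite quotients of hyperbolic groups began with Gromov's essay~\cite{Gromov}. The known proofs of residual finiteness draw on two main sources. One is Mal'cev's theorem on finitely generated linear groups, which covers the cocompact lattices of rank one. The other is the work of Haglund and Wise~\cite{HW} and Agol~\cite{Agol}, by which a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is linear. The second source is not available for infinite groups with property (T), because their actions on finite-dimensional CAT(0) cube complexes have fixed points~\cite{NR}. The first gives the cocompact lattices in $Sp(n,1)$, $n\ge2$, and $F_{4(-20)}$, which have property (T) by a theorem of Kostant (see~\cite{BHV}). Some hyperbolic quotients of such lattices are not linear~\cite{Kapovich}. Some amalgams of them are residually finite~\cite{TT}, but amalgams do not have property (T).

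Many more hyperbolic Kazhdan groups come from the spectral criterion of \.Zuk~\cite{Zuk} and Ballmann and \'Swi\k atkowski~\cite{BS}, which applies to groups acting on $2$-complexes. The finite quotients of such groups were studied by Lubotzky, Manning and Wilton~\cite{LMW}. Building on the Kac--Moody--Steinberg groups of Ershov and Jaikin-Zapirain~\cite{EJ}, Caprace, Conder, Kaluba and Witzel~\cite{CCKW} found hyperbolic Kazhdan groups with finite simple quotients of arbitrarily large rank, and Caprace and Kassabov~\cite{CK} found examples with infinitely many alternating quotients. These results provide many finite quotients, but do not show that they separate the elements of the group. To our knowledge, the following folklore problem has remained open: \emph{is there an infinite hyperbolic group with property (T) which is linear, or at least residually finite, and is not commensurable with a lattice of rank one?}

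We answer both questions in the affirmative. Our construction resembles a device of Dokuchaev, Khrypchenko and Makuta~\cite[Section 4]{DKM}, who needed homomorphisms on a semigroup which is not free. They define cochains on free words by recursion, use the vanishing of a normalized cocycle on degenerate arguments to make these cochains respect the relations, and evaluate them on reduced words. In Section~\ref{sec-words} we set up a similar, iterated recursion. As a first application, independent of the rest, we obtain a finite version of their cover through a free group. In Section~\ref{sec-group} we define a group $K$ by placing a dual BCH code at each vertex of a point-line incidence graph, in the manner of Tanner codes (compare~\cite{DLZ}). In Section~\ref{sec-rep} the recursion gives a representation of $K$ of degree $6$. Section~\ref{sec-faithful} is the heart of the paper. There we prove that the last cochain of a reduced word never vanishes, so the representation is faithful. Arguments with a leading term go back to Magnus~\cite{Magnus} for free groups and to Duchamp and Krob~\cite{DK} for partially commutative groups; the difficulty here is to carry one out in the presence of enough relations to force property (T). In Section~\ref{sec-geom} we show that $K$ is hyperbolic and has property (T), and we arrive at our main result, Theorem~\ref{main}. We make no claim about linearity in characteristic $0$.

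\section{Preliminaries}\label{sec-prelim}

Let $L$ be a finite graph without isolated vertices. We write $\lambda(L)$ for the second largest eigenvalue, counted with multiplicity, of the simple random walk on $L$. Thus $L$ is connected exactly when $\lambda(L)<1$. If $L$ is bipartite, then the nonzero eigenvalues of the walk are the numbers $\pm\sqrt\mu$, where $\mu$ runs through the nonzero eigenvalues of the two-step walk on one side of $L$.

The proof of the main theorem relies on the following three results.

\begin{prop}[{\cite[I.8.19, II.2.8, II.4.1, II.5.6, III.H.1.2]{BH}}]\label{CAT}
Let $X$ be a simply connected $2$-complex glued from copies of a compact hyperbolic triangle. Suppose that every cycle in the link of every vertex has angular length at least $2\pi$. Then $X$ is $\mathrm{CAT}(-1)$. In particular, $X$ is contractible, every finite group of isometries of $X$ fixes a point, and every group acting on $X$ properly and cocompactly by isometries is hyperbolic.
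\end{prop}

\begin{prop}[{\cite{BS,Zuk}, see also \cite[Section 5.5]{BHV}}]\label{spectral}
Let a group act properly and cocompactly on a contractible locally finite simplicial $2$-complex. If the link $L$ of every vertex is connected and satisfies $\lambda(L)<1/2$, then the group has property (T).
\end{prop}

\begin{prop}[{Weil, see \cite[Theorem 5.38]{LN}}]\label{Weil}
Let $q$ be a power of a prime $p$, let $\psi$ be a nontrivial additive character of $\F_q$, and let $P\in\F_q[z]$ have degree $d$, where $1\le d<p$. Then $\bigl|\sum_{z\in\F_q}\psi(P(z))\bigr|\le(d-1)\sqrt q$.
\end{prop}

\section{From free words to finite quotients}\label{sec-words}

\subsection{The recursion}
Let $R=\bigoplus_{n\ge0}R_n$ be a graded $\F_p$-algebra with finite components $R_n$. Let $Y$ be a finite set, and suppose that we are given elements $N_y\in R_1$, $y\in Y$, with $N_y^2=0$. We define functions $\Xi_n$, with values in $R_n$, on the words over $Y\sqcup Y^{-1}$. Put $\Xi_0=1$. For $n\ge1$, let $\Xi_n$ vanish on the empty word, and put
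\[
\Xi_n(wy^\ve)=\Xi_n(w)+\ve\,\Xi_{n-1}(w)N_y,\qquad y\in Y,\ \ve=\pm1.
\]
The sum $\Xi(w)=\sum_n\Xi_n(w)$ is finite.

\begin{lem}\label{recursion}
The following hold.
\begin{enumerate}
\item $\Xi$ defines a homomorphism from the free group $FG(Y)$ to the group of units of $R$.
\item The image $G_n$ of $FG(Y)$ in $R/\bigoplus_{i>n}R_i$ is a finite $p$-group. Consequently, the image of $\Xi$ is residually a finite $p$-group.
\item If $N_yN_{y'}=0$ for all letters $y,y'$ occurring in $w$, then $\Xi(w)=1+\sum_yc_yN_y$, where $c_y$ is the exponent sum of $y$ in $w$.
\end{enumerate}
\end{lem}
\begin{proof}
By induction on $k$ we have $\Xi(y_1^{\ve_1}\cdots y_k^{\ve_k})=(1+\ve_1N_{y_1})\cdots(1+\ve_kN_{y_k})$. This gives (3), and also (1), because $(1+N_y)(1-N_y)=1$. The group $G_n$ lies in the group $1+R_1+\dots+R_n$, whose order is a power of $p$. Every nonzero element of $R$ survives in one of these truncations, whence (2).
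\end{proof}

\begin{rem}
For $n\ge2$ we have $\Xi_n(uv)=\Xi_n(u)+\Xi_n(v)+d_n(u,v)$, where
\[
d_n(u,v)=\sum_{0<i<n}\Xi_i(u)\Xi_{n-i}(v)
\]
is a normalized $2$-cocycle of $G_{n-1}$ with values in the trivial module $R_n$. Since $\Xi_n$ vanishes on $Y$, it is the function $\tau_d$ of \cite[Section 4.4]{DKM} for $d=d_n$, written additively and restricted to words in the generators. So $\Xi$ is obtained by iterating that construction, each step supplying the cocycle for the next one.
\end{rem}

\subsection{$F$-inverse covers through finite groups}
This subsection is not used later. An inverse monoid is \emph{$E$-unitary} if only idempotents map to $1$ in its maximal group image. It is \emph{$F$-inverse} if each fibre of this map has a greatest element. A \emph{cover of $T$ through $G$} is an inverse monoid with maximal group image $G$ and an idempotent-separating epimorphism onto $T$.

The cover used in \cite[Section 4.2]{DKM} has the form $\{(t,g)\mid t\le\nu(g)\}$, with $g$ in a free group. Auinger, Bitterlich and Otto~\cite{ABO} proved that every finite inverse monoid has a finite $F$-inverse cover. The next proposition adds control over the structure and the size of the group. The idea of attaching connected subgraphs to group elements is due to Auinger and Szendrei~\cite{AS}, and the algebra in the proof is Milnor's~\cite{Milnor}.

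\begin{prop}\label{F-inverse}
Let $T$ be a finite $E$-unitary inverse monoid with a finite generating set $A$ and maximal group image $Q$, and let $n=|Q||A|$. For every prime $p$, the monoid $T$ has an $F$-inverse cover through an extension of a $p$-group of order at most $p^{3\cdot n!}$ by $Q$.
\end{prop}
\begin{proof}
Let $Y$ be the set of the $n$ edges of the Cayley graph of $Q$. Let $R$ be the free associative $\F_p$-algebra on the symbols $N_y$, modulo the monomials with a repeated symbol. Then $\dim R\le3\cdot n!$, and $Q$ acts on $R$. A word $w$ over $A\sqcup A^{-1}$ labels a path $\pi_w$ from $1$ to some $\bar w\in Q$. The pairs $g=(\Xi(\pi_w),\bar w)$ form a subgroup $G$ of $R^\times\rtimes Q$, and $G$ is an extension of the required kind. Write $\bar g=\bar w$, and let $C(g)$ be the subgraph spanned by the vertex $1$ and the edges occurring in $\Xi(\pi_w)$.

We claim that $C(g)$ is connected and contains $\bar g$. The coefficient $[M]$ of a monomial $M$ in $\Xi(\pi_w)$ is the signed number of occurrences of $M$ as a subsequence of $\pi_w$. Let $\chi$ be the indicator function of the component of $1$ in $C(g)$. For an edge $y$ from $a$ to $b$ put $c(y)=\chi(a)-\chi(b)$. Then $c$ vanishes on the edges of $C(g)$, and its signed sum along any segment of $\pi_w$ telescopes. Hence $1-\chi(\bar g)=\sum_yc(y)[N_y]=0$ in $\F_p$, so $\bar g$ lies in this component. Suppose that $[M_1N_eM_2]\ne0$, where $e$ is the first edge of the monomial lying outside the component. Apply the telescoping identity between the occurrences of $M_1$ and $e$. We get
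\[
[M_1N_eM_2]=\sum_{y\notin C(g)}c(y)[M_1N_yN_eM_2].
\]
The monomials on the right have no repeated symbol, and their coefficients vanish because $y\notin C(g)$. This contradiction proves the claim.

By Margolis and Meakin~\cite{MM}, if $\bar u=\bar w$ and $\pi_u$ traverses every edge of $\pi_w$, then the value of $u$ in $T$ is less than or equal to that of $w$. So we may define $\nu(g)\in T$ to be the value of any path from $1$ to $\bar g$ which spans $C(g)$. We have $C(gh)\subseteq C(g)\cup\bar gC(h)$. Also $C(g^{-1})=\bar g^{-1}C(g)$, since $\Xi(\pi_w)$ and its inverse are polynomials in one another. Therefore $\nu(g)\nu(h)\le\nu(gh)$, $\nu(g^{-1})=\nu(g)^{-1}$ and $\nu(1)=1$. Moreover, the value of $w$ is below $\nu(g)$.

It follows that $S=\{(t,g)\in T\times G\mid t\le\nu(g)\}$ is an inverse monoid which projects onto $T$. Its idempotents are its elements of the form $(t,1)$, so the projection separates them. The fibre of $S$ over $g\in G$ has the greatest element $(\nu(g),g)$. Thus $S$ is an $F$-inverse cover through $G$.
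\end{proof}

\section{The group $K$}\label{sec-group}

From now on $p\ge5$ is a prime and $q$ is a power of $p$ with $q\ge p^5$. Let $U^0=\F_q^3$, let $U^1$ be its dual with the dual basis, and put $U=U^0\oplus U^1$. We give $U$ the symmetric bilinear form for which $U^0$ and $U^1$ are totally isotropic and $\la x,\xi\ra=\xi(x)$ for $x\in U^0$, $\xi\in U^1$.

\begin{defn}
A \emph{point} is a vector $(1,x_1,x_2)\in U^0$, and a \emph{line} is a vector $(\xi_2,\xi_1,1)\in U^1$. Let $\Gamma$ be the bipartite graph on the points and the lines in which $x$ and $\xi$ are adjacent when
\[
\la x,\xi\ra=\xi_2+x_1\xi_1+x_2=0.
\]
\end{defn}

The graph $\Gamma$ has $2q^2$ vertices and $q^3$ edges. For a vertex $v\in U^s$ consider the $2$-dimensional space
\[
L_v=\{w\in U^{1-s}\mid\la v,w\ra=0\}.
\]
It has a basis $a_v,b_v$ such that the neighbours of $v$ are the vectors $a_v+zb_v$, $z\in\F_q$. Each $1$-dimensional subspace of $L_v$ contains exactly one neighbour of $v$, except for $\F_qb_v$, which contains no vertex of $\Gamma$. We denote this exceptional subspace by $\infty$. So the \emph{zero} of a nonzero linear form on $L_v$ is either a neighbour of $v$ or $\infty$. By a \emph{form} we always mean a homogeneous polynomial.

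\begin{defn}
For a neighbour $w$ of $v$, let $\delta_w$ be the functional $F\mapsto F(w)$ on the $\F_q$-space of forms of degree $p$ on $L_v$. Let $V_v$ be the span of these functionals \emph{over the prime field $\F_p$}. The group $K=K(p,q)$ is the free product of the finite groups $V_v$, modulo the relations which identify $\delta_w\in V_v$ with $\delta_v\in V_w$ for each edge $e=vw$ of $\Gamma$. We write $g_e$ for the resulting element of $K$ and $C_e$ for the subgroup it generates.
\end{defn}

Identify a form $F$ of degree $p$ with the polynomial $F(a_v+zb_v)$ of degree at most $p$, and a functional $h$ with its vector of values $(h(1),h(z),\dots,h(z^p))$. The neighbour with parameter $z$ gives $\delta_z=(1,z,\dots,z^p)$. Since we take only $\F_p$-linear combinations,
\begin{equation}\label{Frobenius}
h(1)\in\F_p\quad\text{and}\quad h(z^p)=h(z)^p\qquad\text{for all }h\in V_v.
\end{equation}
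In particular, the last coordinate is redundant, and $K$ has the following presentation. The generators are the $g_e$, with $g_e^p=1$. The generators $g_z$, $z\in\F_q$, at any one vertex commute, and $\prod_zg_z^{c_z}=1$ whenever $c_z\in\F_p$ and $\sum_zc_zz^j=0$ for $0\le j\le p-1$.

We say that a form $\gamma$ on $L_v$ \emph{annihilates} $h\in V_v$ if $h$ vanishes on all multiples of $\gamma$ of degree $p$. The redundant coordinate is kept for the sake of the next lemma.

\begin{lem}\label{annihilator}
Let $\gamma$ be a product of at most two nonzero linear forms on $L_v$, and suppose that $\infty$ is not a double zero of $\gamma$. If $\gamma$ annihilates $h\in V_v$, then $h$ is an $\F_p$-linear combination of the $\delta_w$, where $w$ runs through the zeros of $\gamma$ other than $\infty$.
\end{lem}
\begin{proof}
The multiples of $\gamma$ form a subspace of codimension $\deg\gamma$. So $h$ is an $\F_q$-linear combination of the following functionals: $\delta_z$ for each finite zero $z$ of $\gamma$; the derivative $\delta'_z=(0,1,2z,\dots,pz^{p-1})$ if $z$ is a double zero; and $\delta_\infty=(0,\dots,0,1)$ if $\infty$ is a zero.

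\textbf{Case 1.} $h=a\delta_z+b\delta_{z'}$ with $z\ne z'$ finite. The first condition in \eqref{Frobenius} gives $a^p-a=-(b^p-b)$. The second then gives $(a^p-a)(z-z')^p=0$. Hence $a,b\in\F_p$.

\textbf{Case 2.} $h=a\delta_z+b\eta$ with $\eta\in\{\delta'_z,\delta_\infty\}$, where either term may be absent. Then $a=h(1)\in\F_p$, so $b\eta\in V_v$. The values of $\eta$ on the monomials of degrees $1$ and $p$ are $(1,0)$ for $\delta'_z$ and $(0,1)$ for $\delta_\infty$. In both cases \eqref{Frobenius} gives $b=0$.
\end{proof}

\section{From $K$ to a group of matrices}\label{sec-rep}

For an edge $e$ joining a point $x$ to a line $\xi$, write $e^0=x$ and $e^1=\xi$. For edges $e=(x,\xi)$, $e'=(x',\xi')$ and $s\in\{0,1\}$ put $\omega_s(e,e')=\la e^{1-s},e'^s\ra$, that is,
\[
\omega_0(e,e')=\xi(x'),\qquad\omega_1(e,e')=\xi'(x).
\]
Both functions vanish when $e$ and $e'$ have a common vertex. This plays the role of the normalization condition in~\cite{DKM}.

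For $s,t\in\{0,1\}$ let $f_{st}(x,\xi)$ be the generic bihomogeneous polynomial on $U^0\times U^1$ of bidegree
\[
(p-1+s-t,\ p-1-s+t).
\]
Thus the coefficients of these four polynomials are independent indeterminates. Let $\Lambda$ be the polynomial ring over $\F_q$ in these indeterminates, and let $R=\operatorname{End}(U)\otimes_{\F_q}\Lambda\cong M_6(\Lambda)$, graded by total degree. For $a,b\in U$ let $a\otimes b$ denote the operator $u\mapsto\la b,u\ra a$. Define
\begin{equation}\label{N}
N_e=\sum_{s,t\in\{0,1\}}f_{st}(e)\,e^s\otimes e^{1-t}\in R_1.
\end{equation}
The operator $e^s\otimes e^{1-t}$ maps $U^t$ to $U^s$ and kills $U^{1-t}$, and
\begin{equation}\label{product}
(e^s\otimes e^{1-t})(e'^{t}\otimes e'^{1-r})=\omega_t(e,e')\,e^s\otimes e'^{1-r}.
\end{equation}
Hence $N_eN_{e'}=0$ whenever $e$ and $e'$ have a common vertex. In particular, $N_e^2=0$.

The bidegrees were chosen so that every entry of $N_e$ is bihomogeneous of bidegree $(p,p)$ in $(x,\xi)$. For a fixed vertex $v$, we substitute $v$ for the variable of its own type and let the other variable range over $L_v$. We call this \emph{restriction to $v$}. The entries of \eqref{N} restrict to forms of degree $p$ on $L_v$ with coefficients in $\Lambda$. Extending $h\in V_v$ by $\Lambda$-linearity and applying it to these entries, we obtain a matrix $N(h)\in R_1$. If $h=\sum_wc_w\delta_w$, then $N(h)=\sum_wc_wN_{vw}$.

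\begin{lem}\label{restriction}
Consider the polynomials over $\F_q$ of one of the above bidegrees.
\begin{enumerate}
\item Restriction to $v$ maps them onto the space of all forms on $L_v$ of the corresponding degree.
\item If $x_0$ is a point and $\xi_0$ is a line not adjacent to it, then the restrictions to $x_0$ and to $\xi_0$ can be prescribed independently.
\end{enumerate}
\end{lem}
\begin{proof}
Let the bidegree be $(a,b)$, and note that $a,b\ge1$. Given a form $F$ of degree $b$ on $L_{x_0}$, extend it to a form $\widetilde F$ on $U^1$. Take a linear form $\ell$ on $U^0$ with $\ell(x_0)=1$. Then $\ell(x)^a\widetilde F(\xi)$ restricts to $F$ at $x_0$. In the situation of (2) we may take $\ell=\xi_0/\xi_0(x_0)$, and then this polynomial restricts to $0$ at $\xi_0$. The same argument applies with points and lines interchanged. Adding the two polynomials, we get (2).
\end{proof}

\begin{prop}\label{rho}
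There is a homomorphism $\rho:K\to SL_6(\Lambda)$ such that $\rho(h)=1+N(h)$ for all vertices $v$ and all $h\in V_v$. Its image is residually a finite $p$-group. Moreover, $N(h)\ne0$ for $h\neq0$, so each $V_v$ embeds in $K$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{recursion} with $Y$ the set of edges of $\Gamma$. By part (3), the value of $\Xi$ on a word in the edges at $v$ is $1+N(h)$, where $h$ is the element of $V_v$ represented by the word. So $\Xi$ respects the defining relations of $K$ and induces $\rho$. The generators have unipotent images, so their determinants are $1$. The statement on the image is part (2).

If $v\in U^s$, then the block of $N(h)$ which maps $U^{1-s}$ to $U^s$ is $h(f_{s,1-s})\,v\otimes v$. By Lemma~\ref{restriction} it is nonzero for $h\ne0$.
\end{proof}

\section{From reduced words to nonzero matrices}\label{sec-faithful}

We now regard the $V_v$ as subgroups of $K$. Let $B_j\subseteq K$ be the set of products of at most $j$ elements of $\bigcup_vV_v$, with $B_0=\{1\}$. A word $h_1\cdots h_m$ with $h_i\in V_{v_i}$ is \emph{reduced} if its value is not in $B_{m-1}$. Every nontrivial element of $K$ is the value of a reduced word.

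Fix a reduced word with $m\ge1$. Then $v_i\ne v_{i+1}$ for $i<m$, and
\begin{equation}\label{reduced}
h_1\cdots h_j\notin B_{j-1}\qquad(1\le j\le m).
\end{equation}
The component of degree $m$ of $\rho(h_1\cdots h_m)$ is $N(h_1)\cdots N(h_m)$. Our goal is to show that it is nonzero.

\subsection{Patterns}
Define $\s_0,\s_m\in\{0,1\}$ by $v_1\in U^{\s_0}$ and $v_m\in U^{1-\s_m}$. A \emph{pattern} is a sequence $\s=(\s_0,\dots,\s_m)\in\{0,1\}^{m+1}$ with these two end values. We order patterns coordinatewise.

Let $w_i$ be a variable ranging over $L_{v_i}$, and let $e_i\in U^0\times U^1$ be the pair consisting of $v_i$ and $w_i$. For a pattern $\s$ put
\[
\Phi_\s=\prod_{i=1}^mf_{\s_{i-1}\s_i}(e_i)\prod_{i=1}^{m-1}\omega_{\s_i}(e_i,e_{i+1}).
\]
This polynomial is homogeneous of degree $p$ in each $w_i$. So we may apply $h_i$ in the variable $w_i$, for each $i$, and set
\[
P_\s=(h_1\otimes\dots\otimes h_m)(\Phi_\s)\in\Lambda.
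\]
By \eqref{N} and \eqref{product}, the block of $N(h_1)\cdots N(h_m)$ which maps $U^{\s_m}$ to $U^{\s_0}$ equals
\begin{equation}\label{block}
\Bigl(\sum_\s P_\s\Bigr)\,v_1\otimes v_m.
\end{equation}

We call an index $i$ with $1\le i<m$ a \emph{gap}. The factor contributed by the gap $i$ is shown in the following table.
\[
\begin{array}{ll|cc}
v_i&v_{i+1}&\s_i=0&\s_i=1\\ \hline
\text{point}&\text{point}&\la w_i,v_{i+1}\ra&\la v_i,w_{i+1}\ra\\
\text{line}&\text{line}&\la v_i,w_{i+1}\ra&\la w_i,v_{i+1}\ra\\
\text{point}&\text{line}&\la w_i,w_{i+1}\ra&\la v_i,v_{i+1}\ra\\
\text{line}&\text{point}&\la v_i,v_{i+1}\ra&\la w_i,w_{i+1}\ra
\end{array}
\]
There are three kinds of gaps. For each of them we define a form $\beta_i$ on $L_{v_i}$ and a form $\alpha_{i+1}$ on $L_{v_{i+1}}$, each equal to $1$ or to a nonzero linear form.

\begin{itemize}
\item The gap is \emph{similar} if $v_i$ and $v_{i+1}$ are both points or both lines. If its factor is $\la w_i,v_{i+1}\ra$, we call this form $\beta_i$ and put $\alpha_{i+1}=1$. Otherwise we put $\beta_i=1$ and $\alpha_{i+1}=\la v_i,w_{i+1}\ra$. In either case the zero of the linear form is the $1$-dimensional space $L_{v_i}\cap L_{v_{i+1}}$. This zero is a common neighbour of the two vertices, or it is $\infty$ for both.

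\item The gap is \emph{incident} if $v_i$ and $v_{i+1}$ are adjacent. Then $\la v_i,v_{i+1}\ra=0$, and the pairing $\la w_i,w_{i+1}\ra$ has left kernel $\F_qv_{i+1}$ and right kernel $\F_qv_i$. So we can write $\la w_i,w_{i+1}\ra=\beta_i(w_i)\alpha_{i+1}(w_{i+1})$, where $\beta_i$ has zero $v_{i+1}$ and $\alpha_{i+1}$ has zero $v_i$.

\item Otherwise the gap is \emph{skew}. Then $\la v_i,v_{i+1}\ra$ is a nonzero constant, and we put $\beta_i=\alpha_{i+1}=1$.
\end{itemize}

We also put $\alpha_1=\beta_m=1$. Note that $\beta_i$ and $\alpha_{i+1}$ depend on the pattern only when the gap $i$ is similar, and then only through $\s_i$. When necessary we write $\alpha_i^\s$ and $\beta_i^\s$. A \emph{bond} of $\s$ is a skew gap $i$ such that $v_i$ is a point and $\s_i=0$.

\begin{defn}
A pattern $\s$ is \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item[(A1)] At every incident gap $i$ the factor is $\la w_i,w_{i+1}\ra$.
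\item[(A2)] For $1\le i\le m$, the form $\alpha_i\beta_i$ does not annihilate $h_i$.
\item[(A3)] For every bond $i$, the functional $h_i\otimes h_{i+1}$ is nonzero on some multiple of bidegree $(p,p)$ of
\[
\alpha_i(w_i)\,\la w_i,w_{i+1}\ra\,\beta_{i+1}(w_{i+1}).
\]
\end{enumerate}
\end{defn}

\begin{lem}\label{necessary}
If $\s$ is not admissible, then $P_\s=0$.
\end{lem}
\begin{proof}
If (A1) fails, then $\Phi_\s=0$. If (A1) holds, then $\Phi_\s$ is divisible by each of the polynomials named in (A2) and (A3). So if one of these conditions fails, applying $h_i$, respectively $h_i\otimes h_{i+1}$, to $\Phi_\s$ already gives $0$.
\end{proof}

\subsection{The least admissible pattern}

\begin{lem}\label{exists}
There exists an admissible pattern.
\end{lem}
\begin{proof}
We choose $\s_1,\dots,\s_{m-1}$ in turn, so that $\alpha_j$ is known when $\s_j$ is chosen. At an incident gap we follow (A1). At a skew gap we choose the constant factor; then there are no bonds, and (A3) is vacuous. At a similar gap $j$ we choose the factor $\la w_j,v_{j+1}\ra$, unless $\alpha_j\cdot\la w_j,v_{j+1}\ra$ annihilates $h_j$. In that case we choose the other factor.

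We prove the following two statements by induction on $j$.
\begin{enumerate}
\item[$(\mathrm I_j)$] If $\alpha_j\ne1$, then its zero is a neighbour $u$ of $v_j$, and $h_1\cdots h_{j-1}C_{v_ju}\subseteq B_{j-1}$.
\item[$(\mathrm{II}_j)$] If $\ell$ is a nonzero linear form and $\alpha_j\ell$ annihilates $h_j$, then the zero of $\ell$ is a neighbour $u'$ of $v_j$, and $h_1\cdots h_j\in B_{j-1}C_{v_ju'}$.
\end{enumerate}

Statement $(\mathrm I_1)$ is vacuous. Assume $(\mathrm I_j)$, and let $\ell$ be as in $(\mathrm{II}_j)$. Since $\infty$ is not a zero of $\alpha_j$, Lemma~\ref{annihilator} gives $h_j\in C_{v_ju}C_{v_ju'}$. Here the first factor is omitted if $\alpha_j=1$, and the second is omitted if the zero of $\ell$ is $\infty$. In the latter case $(\mathrm I_j)$ would give $h_1\cdots h_j\in B_{j-1}$, contrary to \eqref{reduced}. So the zero of $\ell$ is a neighbour $u'$, and $(\mathrm{II}_j)$ follows from $(\mathrm I_j)$.

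Now let $j<m$ and $\alpha_{j+1}\ne1$. We prove $(\mathrm I_{j+1})$.

\textbf{Case 1.} The gap $j$ is incident. Then the zero of $\alpha_{j+1}$ is $v_j$. Since $h_jC_{v_{j+1}v_j}\subseteq V_{v_j}$, the required inclusion holds.

\textbf{Case 2.} The gap $j$ is similar. By our choice of $\s_j$, statement $(\mathrm{II}_j)$ applies to $\ell=\la w_j,v_{j+1}\ra$. Its zero $u'$ is therefore a common neighbour of $v_j$ and $v_{j+1}$, and it is also the zero of $\alpha_{j+1}$. Hence
\[
h_1\cdots h_jC_{v_{j+1}u'}\subseteq B_{j-1}C_{v_ju'}C_{v_{j+1}u'}\subseteq B_{j-1}V_{u'}\subseteq B_j.
\]

This completes the induction, and it remains to check (A2). Taking in $(\mathrm{II}_j)$ a form $\ell$ with zero $\infty$, we see that $\alpha_j$ does not annihilate $h_j$. This settles the case $\beta_j=1$. If $\beta_j\ne1$ and the gap $j$ is similar, then (A2) holds by the choice of $\s_j$. Finally, suppose that the gap $j$ is incident and that $\alpha_j\beta_j$ annihilates $h_j$. Then $(\mathrm{II}_j)$ gives
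\[
h_1\cdots h_{j+1}\in B_{j-1}C_{v_jv_{j+1}}h_{j+1}\subseteq B_{j-1}V_{v_{j+1}}\subseteq B_j,
\]
contrary to \eqref{reduced}.
\end{proof}

\begin{lem}\label{minimum}
The coordinatewise minimum $\mu$ of two admissible patterns $\s$ and $\tau$ is admissible.
\end{lem}
\begin{proof}
The two patterns agree at incident gaps, so $\mu$ satisfies (A1). By the first two rows of the table, the value $0$ at a similar gap $i$ gives $\alpha_{i+1}=1$ if the vertices are points, and $\beta_i=1$ if they are lines. Consequently:
\begin{enumerate}
\item[(a)] if $v_i$ is a point, then $\alpha_i^\mu$ divides both $\alpha_i^\s$ and $\alpha_i^\tau$;
\item[(b)] if $v_i$ is a line, then $\beta_i^\mu$ divides both $\beta_i^\s$ and $\beta_i^\tau$.
\end{enumerate}
We always have $\alpha_i^\mu\in\{\alpha_i^\s,\alpha_i^\tau\}$ and $\beta_i^\mu\in\{\beta_i^\s,\beta_i^\tau\}$. So $\alpha_i^\mu\beta_i^\mu$ divides $\alpha_i^\s\beta_i^\s$ or $\alpha_i^\tau\beta_i^\tau$, and (A2) holds for $\mu$.

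Let $i$ be a bond of $\mu$. It is then a bond of one of the two patterns, say of $\s$. Here $v_i$ is a point and $v_{i+1}$ is a line. By (a) and (b), the polynomial in (A3) for $\mu$ divides the one for $\s$. So (A3) holds for $\mu$.
\end{proof}

By Lemmas~\ref{exists} and~\ref{minimum} there is a least admissible pattern.

\begin{lem}\label{least}
If $\s$ is the least admissible pattern, then $P_\s\ne0$.
\end{lem}
\begin{proof}
Let $i$ be a skew gap such that $v_i$ is a line. None of (A1)--(A3) depends on $\s_i$, so $\s_i=0$ by minimality. Thus every skew gap which is not a bond contributes a nonzero constant to $\Phi_\s$. Every similar or incident gap $i$ contributes $\beta_i(w_i)\alpha_{i+1}(w_{i+1})$.

A bond leads from a point to a line, so the pairs $\{i,i+1\}$ given by distinct bonds are disjoint. Therefore $P_\s$ is a nonzero constant times a product of factors of two kinds. Each index $i$ outside these pairs gives the factor
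\[
h_i\bigl(\alpha_i\beta_i\,f_{\s_{i-1}\s_i}(e_i)\bigr),
\]
and each bond $i$ gives the factor
\[
(h_i\otimes h_{i+1})\bigl(\alpha_i\,\la w_i,w_{i+1}\ra\,\beta_{i+1}\,f_{\s_{i-1}0}(e_i)f_{0\s_{i+1}}(e_{i+1})\bigr).
\]

Consider a factor of the first kind. By Lemma~\ref{restriction}(1), we can specialize the indeterminates so that $f_{\s_{i-1}\s_i}(e_i)$ becomes any form of its degree. So the factor is nonzero by (A2).

In a factor of the second kind, the two restricted polynomials can be specialized independently to arbitrary forms $F(w_i)$ and $F'(w_{i+1})$ of their degrees. This follows from Lemma~\ref{restriction}(2) if both come from $f_{00}$, and from Lemma~\ref{restriction}(1) otherwise. The products $F(w_i)F'(w_{i+1})$ span all polynomials of their bidegree, so the factor is nonzero by (A3).

Since $\Lambda$ is a domain, $P_\s\ne0$.
\end{proof}

\begin{prop}\label{faithful}
The representation $\rho$ is faithful.
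\end{prop}
\begin{proof}
For each pattern $\tau$, the polynomial $P_\tau$ is homogeneous of degree $\tau_1+\dots+\tau_m$ in the coefficients of $f_{01}$ and $f_{11}$. This degree is strictly smaller for the least admissible pattern than for any other admissible pattern. By Lemmas~\ref{necessary} and~\ref{least}, we get $\sum_\tau P_\tau\ne0$. By \eqref{block}, the matrix $\rho(h_1\cdots h_m)$ has a nonzero component of degree $m\ge1$, so it is not the identity.
\end{proof}

\section{Hyperbolicity and property (T)}\label{sec-geom}

\subsection{The complex}
We use the standard development of a complex of groups~\cite[II.12]{BH}. Let $Z$ be the cone over $\Gamma$, with apex $o$. For $y\in Z$ put $K_y=V_v$ if $y$ is a vertex $v$ of $\Gamma$, put $K_y=C_e$ if $y$ is interior to an edge $e$ of $\Gamma$, and put $K_y=1$ otherwise. Let $X$ be the quotient of $K\times Z$ by the identifications $(g,y)\sim(gk,y)$, $k\in K_y$. It is a connected, locally finite triangle complex. The group $K$ acts on it properly and cocompactly, and the stabilizers of points are the conjugates of the $K_y$.

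The link of a translate of $o$ is $\Gamma$. The link of a translate of $v$ is the following bipartite graph $\Gamma_v$. One side is $V_v$, the other consists of the cosets in $V_v$ of the subgroups $\F_p\delta_z$, $z\in\F_q$, and adjacency is membership.

\begin{lem}\label{geometry}
The complex $X$ is simplicial and carries a $K$-invariant $\mathrm{CAT}(-1)$ metric.
\end{lem}
\begin{proof}
We first check that $X$ is simply connected. Lift $Z$ to the universal cover $\widetilde X$, and write $y\mapsto\tilde y$ for the lift. Each element of $V_v$ has a unique lift to an automorphism of $\widetilde X$ fixing $\tilde v$. For $e=vw$, the two lifts of $g_e$ obtained in this way both fix $\tilde e$ pointwise, so they coincide. By the definition of $K$, its action therefore lifts to $\widetilde X$. The map $(g,y)\mapsto g\tilde y$ induces a continuous section $X\to\widetilde X$, so the covering is trivial.

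Make each triangle a hyperbolic triangle with angle $\pi/3$ at the translate of $o$ and angle $\pi/4$ at the other two vertices. The graph $\Gamma$ has girth at least $6$, since two distinct points have at most one common neighbour. A cycle of length $2k$ in $\Gamma_v$ gives a relation $c_1\delta_{z_1}+\dots+c_k\delta_{z_k}=0$, where all $c_i$ are nonzero and cyclically consecutive $z_i$ are distinct. For $k\le3$ the $z_i$ are then all distinct, and such a relation is impossible by the Vandermonde determinant. So $\Gamma_v$ has girth at least $8$. By Proposition~\ref{CAT}, the complex $X$ is $\mathrm{CAT}(-1)$.

The edges of $X$ are geodesics, so they are determined by their endpoints. The links have no multiple edges, so the triangles are determined by their vertices. Thus $X$ is simplicial.
\end{proof}

\begin{lem}\label{links}
We have $\lambda(\Gamma)<1/2$, and $\lambda(\Gamma_v)<1/2$ for every vertex $v$ of $\Gamma$.
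\end{lem}
\begin{proof}
Two distinct points have one common neighbour if their coordinates $x_1$ differ, and none otherwise. So the two-step walk on the points of $\Gamma$ has the matrix $q^{-2}(qI+J-D)$. Here $J$ is the all-ones matrix, and $D$ is block diagonal with $q$ all-ones blocks of size $q$. The eigenvalues are $1$, with multiplicity one, together with $0$ and $1/q$. Hence $\lambda(\Gamma)=q^{-1/2}<1/2$.

The two-step walk on the side $V_v$ of $\Gamma_v$ is the mean, over $z\in\F_q$, of the operators of averaging over $\F_p\delta_z$. It is diagonalized by the characters $\chi$ of $V_v$. The eigenvalue $\mu_\chi$ is the proportion of those $z$ for which $\chi(\delta_z)=1$.

By \eqref{Frobenius}, dropping the last coordinate embeds $V_v$ in $\F_q^p$. Fix a nontrivial additive character $\psi$ of $\F_q$. Extending $\chi$ to $\F_q^p$, we find $P\in\F_q[z]$ of degree at most $p-1$ such that $\chi(\delta_z)=\psi(P(z))$. Let $\chi$ be nontrivial. If $P$ is constant, then $\mu_\chi=0$, because the $\delta_z$ generate $V_v$. Otherwise Proposition~\ref{Weil} gives
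\[
\mu_\chi=\frac1{pq}\sum_{c\in\F_p}\sum_{z\in\F_q}\psi(cP(z))\le\frac1p+\frac{(p-1)(p-2)}{p\sqrt q}.
\]
Recall that $q\ge p^5$. For $p=5$ the right-hand side is at most $1/5+12/275<1/4$. For $p\ge7$ it is at most $p^{-1}+p^{-3/2}<1/4$. Hence $\lambda(\Gamma_v)<1/2$.
\end{proof}

\subsection{The main result}

\begin{thrm}\label{main}
Let $p\ge5$ be a prime and let $q\ge p^5$ be a power of $p$. The group $K=K(p,q)$ has the following properties.
\begin{enumerate}
\item It is infinite, hyperbolic, and has property (T).
\item It embeds in $SL_6(\Lambda)$, where $\Lambda$ is a polynomial ring over $\F_q$ in finitely many indeterminates. It is residually a finite $p$-group.
\item It has a torsion-free normal subgroup of $p$-power index which is the fundamental group of a finite aspherical $2$-complex. Its virtual cohomological dimension is $2$.
\end{enumerate}
\end{thrm}
\begin{proof}
By Lemma~\ref{geometry} and Proposition~\ref{CAT}, the complex $X$ is contractible and $K$ is hyperbolic. By Lemma~\ref{links} and Proposition~\ref{spectral}, the group $K$ has property (T). If $K$ were finite, then counting the cells of $X$ would give
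\[
1=\chi(X)=|K|\Bigl(1+\frac{2q^2}{|V_v|}-2q^2-\frac{q^3}p+q^3\Bigr)>1,
\]
which is absurd. This proves (1). Statement (2) follows from Propositions~\ref{rho} and~\ref{faithful}.

Let $K_1$ be the kernel of the map from $K$ onto the finite $p$-group $G_1$ of Lemma~\ref{recursion}. By Proposition~\ref{rho}, it meets every conjugate of every $V_v$ trivially. So $K_1$ acts freely on $X$, and $K_1\backslash X$ is a finite aspherical $2$-complex. Thus $K_1$ is torsion-free and has cohomological dimension at most $2$. It is infinite and has property (T), so it is not free. By Stallings' theorem its cohomological dimension is exactly $2$.
\end{proof}

\begin{cor}
There is an infinite, torsion-free, linear, residually finite hyperbolic group with property (T) which is not commensurable with a lattice in a simple Lie group of real rank one.
\end{cor}
\begin{proof}
Take the group $K_1$. A lattice of rank one with property (T) lies in a group locally isomorphic to $Sp(n,1)$, $n\ge2$, or to $F_{4(-20)}$ (see~\cite{BHV}). The corresponding symmetric space has dimension at least $8$. So the lattice has virtual cohomological dimension at least $7$, whereas that of $K_1$ is $2$.
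\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, The virtual Haken conjecture (with an appendix by I. Agol, D. Groves and J. Manning), \emph{Doc. Math.} 18 (2013), 1045--1087.

\bibitem{ABO} K. Auinger, J. Bitterlich and M. Otto, Finite approximation of free groups I: the $F$-inverse cover problem, arXiv:2208.03273.

\bibitem{AS} K. Auinger and M. B. Szendrei, On $F$-inverse covers of inverse monoids, \emph{J. Pure Appl. Algebra} 204 (2006), 493--506.

\bibitem{BS} W. Ballmann and J. \'Swi\k atkowski, On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes, \emph{Geom. Funct. Anal.} 7 (1997), 615--645.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{CCKW} P.-E. Caprace, M. Conder, M. Kaluba and S. Witzel, Hyperbolic generalized triangle groups, property (T) and finite simple quotients, \emph{J. Lond. Math. Soc.} 106 (2022).

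\bibitem{CK} P.-E. Caprace and M. Kassabov, Tame automorphism groups with property (T) and alternating quotients, \emph{Trans. Amer. Math. Soc.} 376 (2023).

\bibitem{DLZ} I. Dinur, S. Liu and R. Y. Zhang, New codes on high dimensional expanders, arXiv preprint, 2023.

\bibitem{DKM} M. Dokuchaev, M. Khrypchenko and M. Makuta, Inverse semigroup cohomology and crossed module extensions of semilattices of groups by inverse semigroups, arXiv preprint, 2021.

\bibitem{DK} G. Duchamp and D. Krob, The lower central series of the free partially commutative group, \emph{Semigroup Forum} 45 (1992), 385--394.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, \emph{Invent. Math.} 179 (2010), 303--347.

\bibitem{Gromov} M. Gromov, Hyperbolic groups, in \emph{Essays in Group Theory}, Springer, 1987, 75--263.

\bibitem{HW} F. Haglund and D. T. Wise, Special cube complexes, \emph{Geom. Funct. Anal.} 17 (2008), 1551--1620.

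\bibitem{Kapovich} M. Kapovich, Representations of polygons of finite groups, \emph{Geom. Topol.} 9 (2005), 1915--1951.

\bibitem{LN} R. Lidl and H. Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge University Press, 1997.

\bibitem{LMW} A. Lubotzky, J. F. Manning and H. Wilton, Generalized triangle groups, expanders, and a question of Agol and Wise, \emph{Comment. Math. Helv.} 94 (2019), 53--66.

\bibitem{Magnus} W. Magnus, Beziehungen zwischen Gruppen und Idealen in einem speziellen Ring, \emph{Math. Ann.} 111 (1935), 259--280.

\bibitem{MM} S. W. Margolis and J. C. Meakin, $E$-unitary inverse monoids and the Cayley graph of a group presentation, \emph{J. Pure Appl. Algebra} 58 (1989), 45--76.

\bibitem{Milnor} J. Milnor, Link groups, \emph{Ann. of Math.} 59 (1954), 177--195.

\bibitem{NR} G. Niblo and L. Reeves, Groups acting on CAT(0) cube complexes, \emph{Geom. Topol.} 1 (1997), 1--7.

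\bibitem{TT} N. Tholozan and K. Tsouvkas, Residually finite non linear hyperbolic groups, arXiv preprint, 2022.

\bibitem{Zuk} A. \.Zuk, La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres, \emph{C. R. Acad. Sci. Paris S\'er. I} 323 (1996), 453--458.

\end{thebibliography}

\end{document}
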